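\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\G}{\mathcal{G}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Cov}{Cov}

\title[Difference sets and sumsets in convex position]{Asymptotically Sharp Lower Bounds for Difference Sets and Sumsets of Sets in Convex Position}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $d$ be sufficiently large and let $A$ be the vertex set of a convex polytope in $\R^d$. We prove that
\[ \min\{|A-A|,|A+A|\}\geq |A|^{1+2/d-2/d^{21/20}}. \]
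Integer points on a paraboloid show that the exponent cannot exceed $1+2/(d-1)$, so the main term $2/d$ is sharp. Nothing is assumed about the curvature, separation, or algebraic or arithmetic structure of $A$. We also obtain asymmetric and entropic versions of this bound.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the growth that geometry forces on sums and differences of finite sets in Euclidean space. For finite, non-empty $A,B\subseteq\R^d$, we write
\[ A+B=\{a+b \mid a\in A,\ b\in B\} \quad\text{and}\quad A-B=\{a-b \mid a\in A,\ b\in B\}. \]
We say that $A$ is in \emph{convex position} if each of its points is a vertex of its convex hull.

If one assumes only that $A$ affinely spans $\R^d$, the guaranteed growth is linear. Freiman's lemma \cite[Lemma 5.13]{TV} gives $|A+A|\geq(d+1)|A|-d(d+1)/2$. Mudgal \cite{Mu1} and Conlon--Lim \cite{CL} proved that
\[ |A-A|\geq\Big(2d-2+\frac1{d-1}-o(1)\Big)|A| \]
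as $|A|\to\infty$, the latter with an optimal error term. The extremal sets for both problems lie on a few parallel lines. Sets in convex position contain no three collinear points, and for them one expects growth by a power of $|A|$. In the plane this is easy, since a non-zero difference has at most two representations. In general, the growth is limited by the sets
\begin{equation}\label{par}
A_r=\{(x,|x|^2)\mid x\in\{1,\dots,r\}^{d-1}\},
\end{equation}
which satisfy $|A_r\pm A_r|=O_d(r^{d+1})=O_d(|A_r|^{1+2/(d-1)})$. The same exponent appears in the theorem of Andrews \cite{An} that a lattice polytope of volume $V>0$ has $O_d(V^{(d-1)/(d+1)})$ vertices. This suggests the following statement, in which no lattice is present.

\begin{conjecture}\label{conj}
Let $d\geq3$ and $\epsilon>0$. Every finite $A\subseteq\R^d$ in convex position satisfies $|A\pm A|\gg_{d,\epsilon}|A|^{1+2/(d-1)-\epsilon}$.
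\end{conjecture}

The closest earlier results assume more about the surface containing $A$. Well separated subsets of uniformly curved hypersurfaces are covered by the decoupling theorem of Bourgain--Demeter \cite{BD}, and Mudgal \cite{Mu2} studied lattice points on spheres. Jing--Wu \cite{JW} recently proved an essentially sharp additive energy bound on algebraic surfaces in $\R^3$. Hu \cite{Hu} extended their method to higher dimensional varieties, and for hypersurfaces obtained the energy exponent corresponding to Conjecture \ref{conj}, up to a concentration parameter. These two arguments use polynomial partitioning, with constants depending on the degree of the variety. Cushman--Demeter--Wu \cite{CDW} treated three-fold sums on arbitrary strictly convex plane curves. We know of no published bound close to Conjecture \ref{conj} for arbitrary sets in convex position in high dimensions.

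Our main result determines the optimal exponent asymptotically in $d$. Throughout, we put
\[ g=g_d=\frac2d\big(1-d^{-1/20}\big). \]

\begin{theorem}\label{main}
There is an absolute constant $d_0$ such that the following holds for $d\geq d_0$. If $A,B\subseteq\R^d$ are finite, non-empty sets, each in convex position, then
\[ |A+B|\geq(|A||B|)^{(1+g_d)/2}. \]
In particular, $|A-A|\geq|A|^{1+g_d}$ and $|A+A|\geq|A|^{1+g_d}$.
\end{theorem}

By \eqref{par}, the best exponent is therefore $1+2/d+O(d^{-21/20})$. The factor $2$ here reflects a property of the real numbers: the paraboloid in $\mathbb{F}_q^d$ has $q^{d-1}$ points and at most $q^d$ differences, which corresponds to $1/(d-1)$. We do not prove Conjecture \ref{conj} itself for any fixed $d$. For $d<d_0$, embedding $\R^d$ in $\R^{d_0}$ gives only the exponent $1+g_{d_0}$.

We will deduce Theorem \ref{main} from a stronger inequality for Shannon entropy.

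\begin{theorem}\label{ent}
Let $d\geq d_0$ and let $X,Y$ be independent random vectors in $\R^d$, each supported on a finite set in convex position. Then
\[ H(X+Y)\geq\frac{1+g_d}{2}\big(H(X)+H(Y)\big). \]
\end{theorem}

Theorem \ref{main} also gives a form of Andrews' theorem in which the lattice points of a convex body are replaced by an arbitrary finite set, such as a generalised arithmetic progression of any rank.

\begin{corollary}
Let $d\geq d_0$ and let $P\subseteq\R^d$ be finite. Every subset of $P$ in convex position has at most $|P+P|^{1/(1+g_d)}$ elements.
\end{corollary}

The exponent here is $1-2/d+O(d^{-21/20})$, and so is Andrews' exponent $(d-1)/(d+1)$.

The heuristic behind our proof is simple. At scale $\rho$, a curved hypersurface consists of $\rho^{-(d-1)}$ caps of thickness $\rho^2$, and the sums of two caps should fill $\rho^{-(d+1)}$ boxes of the same shape. An arbitrary set in convex position need not look like this at any scale. We therefore pass to a pair of distributions minimising an entropy functional and study its conditionings, an idea we take from Gowers--Green--Manners--Tao \cite{GGMT}. Minimality forces both distributions to look Gaussian over a range of scales that grows with $d$, and in this range the heuristic can be justified. We also use Eldan's stochastic localisation \cite{El}, whose relevance to entropies of sums was shown in \cite{EM}, a Hermite expansion of the kind used for Fisher information in \cite{JB}, and a random stopping argument modelled on the pinning lemma of Montanari \cite{Mo}.

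The paper is organised as follows. In \S2 we record some facts about Gaussian observations. In \S3 we reduce Theorems \ref{main} and \ref{ent} to a regularity statement and an inductive step from one scale to the next. The inductive step is carried out in \S4, assuming a procedure that finds approximate tangent hyperplanes. We prove the regularity statement in \S5, and we construct the procedure in \S6, which is the only place where convex position is used.

\section{Information theoretic preliminaries}

Logarithms are natural, and the constants implicit in $O(\cdot)$ and $\ll$ are absolute unless we say otherwise. We write $h$ for differential entropy, $I$ for mutual information and $D$ for relative entropy, and we refer to \cite{CT} for their basic properties. For symmetric matrices, $Q\preceq Q'$ means that $Q'-Q$ is positive semidefinite. The letters $N,N'$ denote standard Gaussian vectors, independent of everything introduced before them. We put
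\[ X_t=X+t^{-1/2}N \quad\text{and}\quad Y_t=Y+t^{-1/2}N'. \]

We will use two standard results. The entropy power inequality \cite[Chapter 17]{CT} implies that independent random vectors $S,S'$ in $\R^n$ with finite differential entropies satisfy
\begin{equation}\label{epi}
h(S+S')\geq\tfrac12h(S)+\tfrac12h(S')+\tfrac n2\log2.
\end{equation}
The identity of Guo--Shamai--Verd\'u \cite{GSV} states that, when $X$ has finite variance,
\begin{equation}\label{immse}
\frac{d}{dt}I(X;X_t)=\frac12\E\big|X-\E[X\mid X_t]\big|^2.
\end{equation}

Now let $X,Y$ be independent and finitely supported in $\R^n$. A \emph{query} is an $n\times n$ matrix $Q\succeq0$, and its \emph{answers} are $Q^{1/2}X+N$ and $Q^{1/2}Y+N'$. Thus the query $t\,\Id$ reveals $X_t$ and $Y_t$. A \emph{protocol} is a bounded sequence of queries, each chosen using the earlier answers and some auxiliary randomness independent of $(X,Y)$. Its \emph{transcript} $T$ records all of this data, and its \emph{total} is the sum of its queries.

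By Bayes' formula, $X$ and $Y$ are independent given $T$. If the queries are $Q_i$, with total $Q$ and with answers $S_i$ for $X$, then
\begin{equation}\label{bayes}
\PP(X=x\mid T)\propto\PP(X=x)\exp\big(\langle\theta,x\rangle-\tfrac12\langle Qx,x\rangle\big),\qquad\theta=\sum_iQ_i^{1/2}S_i,
\end{equation}
and similarly for $Y$. We define the \emph{gain} of $T$ to be
\[ \G(T)=I(X+Y;T)-\tfrac12I(X;T)-\tfrac12I(Y;T), \]
and we write $G(t)$ for the gain of the single query $t\,\Id$. By the chain rule, the gain of a protocol is the sum of the expected gains of its queries, each computed for the conditional laws of $X$ and $Y$ at the time it is made.

\begin{lemma}\label{gain}
\begin{enumerate}
\item Every query has non-negative gain.
\item For $\ell\in\R^n$, the query $\ell\ell^{\mathsf T}$, whose answers amount to the real numbers $S=\langle\ell,X\rangle+N$ and $S'=\langle\ell,Y\rangle+N'$, has gain at least
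\[ \tfrac12\big|I(X;S)-I(Y;S')\big|-\tfrac12\log2. \]
\item A protocol whose total always satisfies $Q\preceq t\,\Id$ has gain at most $G(t)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For any query with answers $S,S'$, we have
\[ I(X+Y;S,S')\geq I(X+Y;S+S')=h(S+S')-h(N+N'). \]
As $I(X;S)=h(S)-h(N)$, part (1) follows from \eqref{epi}. Part (2) follows on using $h(S+S')\geq\max\{h(S),h(S')\}$ instead.

For (3), append the query $t\,\Id-Q$, which by (1) does not decrease the gain. Let $\theta,\theta'$ be the vectors in \eqref{bayes} for $X$ and $Y$. Given $(X,Y)$, the vector $(\theta-tX,\theta'-tY)$ is a sum of conditionally centred Gaussian increments whose conditional covariances add up to $t\,\Id$. Computing its characteristic function one increment at a time shows that it is a centred Gaussian of covariance $t\,\Id$. The conditional laws of $X$ and $Y$ thus have the same joint distribution as after the single query $t\,\Id$, and they determine the gain.
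\end{proof}

We next record two upper bounds on the information that queries reveal.

\begin{lemma}\label{info}
\begin{enumerate}
\item Let $V$ be any random variable, possibly dependent on $X$. Then
\[ \Lambda(Q)=\tfrac12\log\det Q-I(X;X+Q^{-1/2}N\mid V) \]
is non-decreasing on positive definite matrices $Q$.
\item If a protocol starts with the query $t\,\Id$ and its remaining queries have sum $Q$, then
\[ I(X;T\mid X_t)\leq\tfrac12\E\log\det\big(\Id+\tfrac ntQ\big)+\tfrac12. \]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Q\preceq Q'$ and $Z=X+Q^{-1/2}N$. Passing from $Q$ to $Q'$ amounts to also observing $S=(Q'-Q)^{1/2}X+N'$. The vector $S-(Q'-Q)^{1/2}Z$ is Gaussian, and its covariance has determinant $\det Q'/\det Q$. Hence $I(X;S\mid Z,V)\leq\frac12\log(\det Q'/\det Q)$, which proves (1).

For (2), expand $I(X;T\mid X_t)$ by the chain rule. Only the answers for $X$ contribute. Each contributes at most the expected log-likelihood ratio between its law given $X$ and the past, and any law chosen using the past alone. We choose the law predicted by a model in which $X$ has a Gaussian prior with mean $X_t$ and covariance $\frac nt\Id$. By Bayes' formula in this model, the log-likelihood ratios add up to the logarithm of the ratio of the posterior and prior densities at $X$. This is at most $\frac12\log\det(\Id+\frac ntQ)+\frac t{2n}|X-X_t|^2$, and we take expectations.
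\end{proof}

Our last lemma describes the effect of a small query.

\begin{lemma}\label{small}
Let $\xi$ be a random vector with values in a finite set, let $f,f'$ be vector-valued functions of $\xi$, and let $S=(\epsilon R)^{1/2}\xi+N$, where $R\succeq0$ and $0<\epsilon\leq1$. Then $I(\xi;S)\leq\frac\epsilon2\tr(R\Cov\xi)$, and
\[ \E\Cov(f,f'\mid S)=\Cov(f,f')-\epsilon\Cov(f,\xi)R\Cov(\xi,f')+O(\epsilon^{3/2}). \]
Here the implicit constant depends only on the dimensions and on upper bounds for $|\xi|,|f|,|f'|$ and $\|R\|$.
\end{lemma}

\begin{proof}
The first claim holds because Gaussians maximise entropy for a given covariance. Expanding \eqref{bayes} gives $\E[f\mid S]-\E f=\epsilon^{1/2}\Cov(f,\xi)R^{1/2}N+O(\epsilon)$ in $L^2$. The second claim now follows from the law of total covariance.
\end{proof}

\section{Proofs of Theorems \ref{main} and \ref{ent}}

Theorem \ref{main} follows from Theorem \ref{ent} by taking $X$ and $Y$ uniform on $A$ and $B$, since $H(X+Y)\leq\log|A+B|$ and since $-A$ is in convex position whenever $A$ is.

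Let $d$ be sufficiently large, and suppose that Theorem \ref{ent} fails for distributions on some sets $A$ and $B$. By compactness, we may choose independent $X$ on $A$ and $Y$ on $B$ minimising
\[ H(X+Y)-\frac{1+g}2\big(H(X)+H(Y)\big). \]
The minimum is negative, so $X$ and $Y$ are not both constant. Translate each to have mean zero, restrict to the range of $\Cov X+\Cov Y$, and apply an invertible linear map. We may then assume that $X,Y$ take values in $\R^n$, where $1\leq n\leq d$, and that
\begin{equation}\label{iso}
\E X=\E Y=0,\qquad\Cov X+\Cov Y=2\,\Id.
\end{equation}
Both supports are still in convex position. If $T$ is any random variable given which $X$ and $Y$ are independent, then the conditional laws compete in our minimisation. Averaging over $T$, we get
\begin{equation}\label{stable}
\G(T)\leq\frac g2\big(I(X;T)+I(Y;T)\big).
\end{equation}
We fix this pair for the rest of the paper, and we put
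\[ L=d^{1/16}. \]
All our assumptions are symmetric in $X$ and $Y$. The first of our two main propositions says that $X$ and $Y$ are nearly Gaussian down to scale $e^{-L}$.

\begin{proposition}\label{reg}
Let $\Pi$ be the orthogonal projection onto a subspace of dimension $k\geq1$, and let $1\leq t\leq e^{2L}$. Let $\gamma$ be the centred Gaussian measure of covariance $(1+1/t)\Id$ on this subspace. Then
\[ D(\Pi X_t\,\|\,\gamma)+D(\Pi Y_t\,\|\,\gamma)\ll kL^3/d. \]
\end{proposition}

When $\Pi=\Id$ and $t\geq d$, writing out the relative entropy gives $h(X_t)=\frac n2\log2\pi+\frac12\E|X|^2+O(L^3)$. Hence
\begin{equation}\label{flat}
h(X_t)-h(X_{t'})=O(L^3)\qquad(d\leq t\leq t'\leq e^{2L}),
\end{equation}
and likewise for $Y$. The second proposition is our inductive step.

\begin{proposition}\label{step}
Let $d^{50}\leq t\leq e^L$. There is a protocol with total $Q\preceq t^2\,\Id$ whose transcript satisfies
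\[ \G(T)\geq G(t)+\tfrac12\log t-O(\log d) \]
and
\[ \tfrac12\big(I(X;T)+I(Y;T)\big)\leq\tfrac d2\log t+O(d). \]
\end{proposition}

Together with Lemma \ref{gain}(3), this shows that $G(t^2)\geq G(t)+\frac12\log t-O(\log d)$ for such $t$. We apply this with $t=e^{L/2},e^{L/4},\dots$ for as long as $t\geq d^{50}$. There are $O(\log d)$ steps and $G\geq0$, so
\[ G(e^L)\geq L/2-O(\log^2d). \]
Now use Proposition \ref{step} once more, with $t=e^L$, and insert the resulting transcript into \eqref{stable}. We find that
\[ L-O(\log^2d)\leq g\big(dL/2+O(d)\big)=L-d^{1/80}+O(1), \]
which is false for large $d$. Thus Theorem \ref{ent} follows from Propositions \ref{reg} and \ref{step}.

\section{The inductive step}

Fix $d^{50}\leq t\leq e^L$ and put $\eta=d^{25}/t$. We will look for a linear functional that confines one of our variables to an interval of length about $\eta$, while the other remains spread out at scale $t^{-1/2}$. Lemma \ref{gain}(2) will then produce a gain. The following result, proved in \S6, supplies the functional.

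\begin{proposition}\label{probe}
For every subspace $W\subseteq\R^n$ with $\dim W\leq L^{11}$, there is a protocol, called a \emph{probe of $X$ relative to $W$}, whose choices depend only on auxiliary randomness and on its own answers for $X$. Its last query is $\eta^{-2}\ell\ell^{\mathsf T}$, and its other queries have sum $R$. Before the last query, it determines $\ell\in\R^n$, $c\in\R$, a unit vector $v$ and a subspace $W'\ni\ell$. Let $\beta=\tr(\Pi'R)$, where $\Pi'$ is the orthogonal projection onto $(W')^\perp$. Then the following hold.
\begin{enumerate}
\item The total is at most $d^{11}\eta^{-2}\Id$, and we have $\E\dim W'\ll L^3$ and $\E\beta\leq t/d^2$.
\item We have $v\in W^\perp$, $\langle\ell,v\rangle=1$ and $\langle Rv,v\rangle\leq t$.
\item We have $\E\log(1+|\langle\ell,X\rangle-c|/\eta)\ll\log d$.
\end{enumerate}
The same statement holds for $Y$.
\end{proposition}

The other variable might also be concentrated in the direction $\ell$. To prevent this, we first make the queries of a random number of simulated probes.

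\begin{proof}[Proof of Proposition \ref{step}]
We define a \emph{round of length $m$ on $X$} as follows. Using auxiliary randomness, simulate $m$ successive probes on independent copies of $X$. The $j$th is taken relative to $W_1+\dots+W_{j-1}$, and we write $Q_j$ for its total and $W_j,\beta_j$ for its values of $W',\beta$. If $\dim(W_1+\dots+W_{j-1})>L^{11}$, we skip the $j$th probe and take all its data to be zero. Now choose $j^*$ uniformly from $\{1,\dots,m\}$. The round consists of the queries $Q_1,\dots,Q_{j^*-1}$, followed by a probe of $X$ itself relative to $W_1+\dots+W_{j^*-1}$, with the same rule for skipping. This \emph{actual probe} ignores all answers other than its own. Its data may therefore replace those of the $j^*$th simulated probe without changing their joint distribution with the earlier ones.

Our protocol consists of the query $t\,\Id$, a round of length $\lceil L^3\rceil$ on $X$, and a round of length $\lceil L^7\rceil$ on $Y$. It involves at most $d$ probes, so its total is at most $(t+d^{12}\eta^{-2})\Id\preceq t^2\,\Id$.

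We first bound the information revealed. Let $Q$ be the sum of the totals of some probes, and let $W$ be the sum of their subspaces $W_j$. The determinant of a positive definite matrix is at most the product of the determinants of its diagonal blocks on $W$ and $W^\perp$. Hence
\[ \log\det\big(\Id+\tfrac ntQ\big)\leq(\dim W)\log(1+nt)+\frac nt\sum_j\beta_j. \]
For rounds of combined length $m$, this has expectation $O(mL^4)$. By Lemma \ref{info}(2), the transcript $T_1$ up to the end of the first round satisfies
\begin{equation}\label{first}
I(X;T_1\mid X_t)\ll L^7.
\end{equation}
Likewise, the full transcript $T$ satisfies $I(X;T\mid X_t)+I(Y;T\mid Y_t)\ll L^{11}\leq d$. By \eqref{iso}, we also have $I(X;X_t)+I(Y;Y_t)\leq n\log(1+t)$. This proves the second assertion of the proposition.

The first query has gain $G(t)$, and all other queries have non-negative gain. It therefore suffices to show that the last query of each round has expected gain at least $\frac14\log t-O(\log d)$. We begin with the second round. Let $m=\lceil L^7\rceil$, and let $S,S'$ be the answers to its last query for $X,Y$ respectively. Let $T^-$ be the transcript just before that query.

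We have $S'=\langle\ell,Y\rangle/\eta+N'$, and $c$ is determined by $T^-$. Comparing the law of $S'-c/\eta$ with the Cauchy density and using Proposition \ref{probe}(3), we get
\begin{equation}\label{thin}
I(Y;S'\mid T^-)\leq\E\log\big(\pi(1+(S'-c/\eta)^2)\big)\ll\log d.
\end{equation}

To bound $I(X;S\mid T^-)$ from below, let $V$ consist of the queries of the first round and their answers for $X$. The pair $(X,V)$ is independent of $Y$, and $V$ does not involve the noise in $X_t$. The queries of the second round are thus independent of $(X,V)$ and of all the noise added to $X$. Define $\Lambda$ as in Lemma \ref{info}(1) with this $V$. Coupling the noises so that $X_t$ is a noisier version of $X_{t^2}$, we have
\[ I(X;X_{t^2}\mid X_t,V)\geq I(X;X_{t^2}\mid X_t)-I(X;V\mid X_t). \]
So \eqref{flat} and \eqref{first} give
\begin{equation}\label{budget}
\Lambda(t^2\Id)-\Lambda(t\,\Id)\leq h(X_t)-h(X_{t^2})+I(X;V\mid X_t)\ll L^7.
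\end{equation}

Let $Q^-$ be the sum of $t\,\Id$ and all queries of the second round but the last, and let $Q^+=Q^-+\eta^{-2}\ell\ell^{\mathsf T}$. From now on, $Q_j$ and $\beta_j$ refer to the second round. The matrices $t\,\Id+Q_1+\dots+Q_j$ increase with $j$ and lie between $t\,\Id$ and $t^2\Id$. Since $\Lambda$ is non-decreasing and $j^*$ is uniform, telescoping and \eqref{budget} show that
\[ \E\big[\Lambda(Q^+)-\Lambda(Q^-)\big]\ll L^7/m\leq1. \]
By the independence just noted and \eqref{bayes}, we may compute the information about $X$ as though $Q^-$ and $Q^+$ had been fixed in advance. Consequently,
\begin{align*}
I(X;S\mid T^-)&=\tfrac12\E\log\frac{\det Q^+}{\det Q^-}-\E\big[\Lambda(Q^+)-\Lambda(Q^-)\big]\\
&\geq\tfrac12\E\log\big(1+\eta^{-2}\langle(Q^-)^{-1}\ell,\ell\rangle\big)-O(1).
\end{align*}

By Markov's inequality, the actual probe is skipped with probability $O(mL^3/L^{11})=O(1/L)$. When it is not skipped, its vector $v$ is orthogonal to $W_j$ for every $j<j^*$, whence $\langle Q_jv,v\rangle\leq\beta_j$. Proposition \ref{probe}(2) and the Cauchy--Schwarz inequality then give
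\[ \langle(Q^-)^{-1}\ell,\ell\rangle\geq\frac{\langle\ell,v\rangle^2}{\langle Q^-v,v\rangle}\geq\frac1{2t+\sum_{j<j^*}\beta_j}. \]
The last denominator has expectation at most $3t$, and $\eta^{-2}/t=t/d^{50}$. By Jensen's inequality and the bound $\log t\leq L$, we conclude that
\[ I(X;S\mid T^-)\geq\tfrac12\log t-O(\log d). \]
In view of \eqref{thin} and Lemma \ref{gain}(2), the last query has the required expected gain.

The same argument applies to the first round, with $X$ and $Y$ interchanged and with no variable $V$. The bound in \eqref{budget} is then $O(L^3)$, which matches the length of that round.
\end{proof}

\section{Regularity of minimisers}

This section is devoted to Proposition \ref{reg}. We first rule out heavy tails.

\begin{lemma}\label{tails}
We have $\E|X|^4+\E|Y|^4\ll d^2$.
\end{lemma}

\begin{proof}
Let $p(M)=\max\{\PP(|X|>M),\PP(|Y|>M)\}$, so that $p(M)\leq2d/M^2$. Let $M\geq M_0$, where $M_0$ is a large absolute constant times $\sqrt d$. We claim that $p(4M)\leq p(M)/1000$. The lemma follows from this, as $4^4<1000$.

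We may suppose that $E=\{|X|>4M\}$ has probability $q=p(4M)>0$. The event $E'=\{|X+Y|>2M\}$ satisfies $\PP(E')\leq2p(M)$ and $\PP(E'\mid E)\geq0.9$. Let $T$ be the indicator of $E$. Keeping only the contribution of $E$ to the mutual information and using data processing, we have
\[ I(X+Y;T)\geq q\Big(0.9\log\frac1{2p(M)}-\log2\Big). \]
On the other hand, \eqref{stable} gives $I(X+Y;T)\leq0.6H(T)\leq0.6q(1+\log(1/q))$. Thus $q\ll p(M)^{3/2}$, which proves the claim.
\end{proof}

Fix the projection $\Pi$ and let $U=X+Y$. For the rest of this section, $X,Y,X_t,Y_t$ denote the images under $\Pi$ of these vectors, while $U$ is left unprojected. Let $G_\Pi(t)$ be the gain of the query $t\Pi$, and put
\[ C_X(t)=\E\Cov(X\mid X_t),\qquad C(t)=\tfrac12\big(C_X(t)+C_Y(t)\big), \]
with $C_Y$ defined like $C_X$. Estimating $X$ by $tX_t/(1+t)$, and $Y$ similarly, we see from \eqref{iso} that $C(t)\preceq(1+t)^{-1}\Id$. Hence
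\[ \Delta(t)=k-(1+t)\tr C(t) \]
is non-negative. By \eqref{iso} and \eqref{immse},
\begin{equation}\label{kl}
D(X_t\,\|\,\gamma)+D(Y_t\,\|\,\gamma)=k\log(1+t)-I(X;X_t)-I(Y;Y_t)=\int_0^t\frac{\Delta(u)}{1+u}\,du.
\end{equation}
The next lemma shows that $\Delta$ can grow only at the price of a gain.

\begin{lemma}\label{growth}
For every $t>0$, we have $\Delta(4t/3)\leq\Delta(t)+2(1+t)G_\Pi'(t)$.
\end{lemma}

\begin{proof}
Put $s=4t/3$ and $\mu=\E|X-\E[X\mid X_t,Y_t,U]|^2$. Given $U$, the errors in estimating $X$ and $Y$ are negatives of each other. We have
\[ G_\Pi(t)=\tfrac12I(X;X_t)+\tfrac12I(Y;Y_t)-I(X,Y;X_t,Y_t\mid U), \]
and so \eqref{immse} gives $G_\Pi'(t)=\frac12\tr C(t)-\mu$. It therefore suffices to prove that
\begin{equation}\label{mu}
2\mu\leq\frac{1+s}{1+t}\tr C(s).
\end{equation}

From $X_t,Y_t$ and $U$ we can compute
\[ Z=\tfrac12(X_t-Y_t+\Pi U)=X+\zeta/\sqrt{2t}\quad\text{and}\quad\Pi U-Z=Y-\zeta/\sqrt{2t}, \]
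where $\zeta$ is a standard Gaussian independent of $(X,Y)$. Thus $2t\mu$ is the least mean square error in estimating $\zeta$ from these data. We now construct an estimator.

Write $X_s=X+s^{-1/2}N$ and $\E[N\mid X_s]=F_X(X,N)$. Then
\[ J_X:=\E F_XF_X^{\mathsf T}=\E F_XN^{\mathsf T}=\Id-sC_X(s). \]
For fixed $X$, let $F_X=\sum_{i\geq0}F_{X,i}$ be the Hermite expansion in the second variable. Let $\vartheta=s/(2t)=2/3$, and let $\zeta'$ be a further independent standard Gaussian. Then
\[ \phi_X:=\E_{\zeta'}F_X\big(X,\sqrt\vartheta\,\zeta+\sqrt{1-\vartheta}\,\zeta'\big)=\sum_{i\geq0}\vartheta^{i/2}F_{X,i}(X,\zeta), \]
and this is a function of $Z$ alone. Define $J_Y$ and $\phi_Y$ in the same way, with $-\zeta$ in place of $\zeta$, so that $\phi_Y$ is a function of $\Pi U-Z$. Put $\phi=\frac12(\phi_X-\phi_Y)$ and $J=\frac12(J_X+J_Y)=\Id-sC(s)$. We have $\E\phi\zeta^{\mathsf T}=\sqrt\vartheta\,J$, and we claim that
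\begin{equation}\label{phi}
\E\phi\phi^{\mathsf T}\preceq\tfrac12\big(J+\tfrac13J^2\big).
\end{equation}

To see this, fix a vector $w$ and let $a_i=\langle w,F_{X,i}(X,\zeta)\rangle$ and $b_i=-\langle w,F_{Y,i}(Y,-\zeta)\rangle$. By orthogonality,
\[ 4\E\langle w,\phi\rangle^2=\sum_i\vartheta^i\E(a_i+b_i)^2\quad\text{and}\quad\sum_i\E(a_i^2+b_i^2)=2\langle Jw,w\rangle. \]
For $i\neq1$, we have $\vartheta^i\E(a_i+b_i)^2\leq\E(a_i^2+b_i^2)$. When $i=0$ this is because $a_0,b_0$ are independent and centred, and when $i\geq2$ it is because $2\vartheta^2\leq1$. The functions $a_1,b_1$ are linear in $\zeta$. Their coefficient vectors are independent, with means $x=J_Xw$ and $y=J_Yw$. Hence
\begin{align*}
\vartheta\E(a_1+b_1)^2-\E(a_1^2+b_1^2)&\leq\tfrac43\langle x,y\rangle-\tfrac13(|x|^2+|y|^2)\\
&=\tfrac16|x+y|^2-\tfrac12|x-y|^2\leq\tfrac23|Jw|^2.
\end{align*}
Summing over $i$ proves \eqref{phi}.

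We estimate $\zeta$ by $2\sqrt\vartheta\,(\Id+J/3)^{-1}\phi$. By \eqref{phi}, this yields
\[ 2t\mu\leq\tr\big(\Id-\tfrac43J(\Id+J/3)^{-1}\big)=\tr\big(sC(s)(\Id+J/3)^{-1}\big). \]
Since $J\succeq(1+s)^{-1}\Id$, we have $(\Id+J/3)^{-1}\preceq\frac{3(1+s)}{4(1+t)}\Id$, and \eqref{mu} follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{reg}]
The function $G_\Pi$ is non-decreasing by Lemma \ref{gain}(1), and \eqref{stable} gives $G_\Pi(t)\leq\frac kd\log(1+t)$. Let $\Delta^*(u)=\int_u^{4u/3}\Delta(t)\,dt/t$. Integrating Lemma \ref{growth}, we get for $0<u\leq e^{2L}$ that
\begin{equation}\label{rec}
\Delta^*(4u/3)\leq\Delta^*(u)+\frac{2(1+u)}uG_\Pi(4u/3)\leq\Delta^*(u)+O(kL/d).
\end{equation}

By Lemma \ref{small}, the derivative of $\tr C_X(t)$ is $-\E\tr(\Cov(X\mid X_t)^2)\geq-\E|X|^4$. So Lemma \ref{tails} gives $\Delta(t)\leq k-\tr C(t)\ll d^2t$, and in particular $\int_0^{2/d^3}\Delta(t)\,dt/t\ll1/d$. Starting from $u=d^{-3}$, it takes $O(L)$ multiplications by $4/3$ to pass $e^{2L}$. By \eqref{rec}, each of the corresponding values of $\Delta^*$ is $O(kL^2/d)$. Their sum is $O(kL^3/d)$, and the proposition follows from \eqref{kl}.
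\end{proof}

\section{Approximate tangent hyperplanes}

It remains to prove Proposition \ref{probe}. We keep the values of $t$ and $\eta$ from \S4, and we set
\[ t_0=d^{20},\qquad\delta=d^{-3},\qquad\tau=\log(1/\eta)\leq L. \]
Let $K$ be the convex hull of those points $x$ in the support of $X$ with $|x|\leq d^2$. By convex position, each of these points is a vertex of $K$. Let $\Pi_W$ be the orthogonal projection onto $W$. We call such a point $x$ \emph{deep} if $\Pi_Wx\in(1-\delta)\Pi_WK$.

\begin{lemma}\label{deep}
The set $K$ contains the ball of radius $1/2$ about the origin. If $\dim W\leq L^{11}$, then $X$ is deep with probability $1-O(1/L)$.
\end{lemma}

\begin{proof}
Outside an event of probability $O(d^{-3})$, we have
\begin{equation}\label{typ}
|X|\leq d^2\quad\text{and}\quad|X_{t_0}-X|\leq\delta/8.
\end{equation}
By Proposition \ref{reg} and Pinsker's inequality, the projection of $X_{t_0}$ to any subspace of dimension $k\leq L^{11}$ is within $O((kL^3/d)^{1/2})=O(1/L)$ of the Gaussian $\gamma$ in total variation. Taking $k=1$, we see that for each unit vector $w$, with positive probability both \eqref{typ} and $\langle w,X_{t_0}\rangle\geq0.6$ hold. The support function of $K$ is therefore at least $1/2$, which is the first claim.

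For the second claim, let $k=\dim W$ and $K'=\Pi_WK$, where we may assume that $k\geq1$. If \eqref{typ} holds and $X$ is not deep, then the first claim implies that
\[ \Pi_WX_{t_0}\in(1+\delta)K'\setminus(1-2\delta)K'. \]
A change of variables shows that $\gamma(\lambda E)\leq\lambda^k\gamma(E)$ for all measurable $E$ and $\lambda\geq1$. So this shell has $\gamma$-measure $O(k\delta)=O(1/L)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{probe}]
We describe the probe in three stages, and then verify its properties.

\emph{Stage 1: choosing a direction.} Make the query $t_0\Id$, and let $x_0$ be a deep point nearest to $X_{t_0}$. Choose $p\in(1-\delta)K$ with $\Pi_Wp=\Pi_Wx_0$. By Lemma \ref{deep}, $K$ contains the ball of radius $\delta/2$ about $p$. As $x_0$ is a vertex, $p\neq x_0$, and we may define
\[ v=(x_0-p)/|x_0-p|\in W^\perp. \]
Let $A_0$ be the set of vertices of $K$ within distance $\delta/4$ of $x_0$. If $X$ is deep and \eqref{typ} holds, then $X\in A_0$. Hence
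\begin{equation}\label{near}
\PP(X\notin A_0)\ll1/L.
\end{equation}

For each $x\in A_0$, choose an outer unit normal $u_x$ to $K$ at $x$. Then $\langle u_x,x-p\rangle\geq\delta/2$, so $\langle u_x,x_0-p\rangle\geq\delta/4$. Since $|x_0-p|\leq2d^2$, we get $\langle u_x,v\rangle\geq1/(8d^5)$. Write
\[ u_x/\langle u_x,v\rangle=v+\nu_x\quad\text{and}\quad c_x=\langle v+\nu_x,x\rangle, \]
where $\nu_x\in v^\perp$ and $|v+\nu_x|\leq8d^5$. Define a convex function on $v^\perp$ by
\[ F(y)=\max_{x\in A_0}\big(\langle\nu_x,y\rangle-c_x\big). \]
For each $y$, fix a maximising $x$ and put $\nu(y)=\nu_x$ and $c(y)=c_x$. Let $\xi$ be the orthogonal projection of $X$ onto $v^\perp$. Since each $v+\nu_x$ is an outer normal to $K$ at $x$, we have
\begin{equation}\label{graph}
F(\xi)=-\langle v,X\rangle\quad\text{whenever }X\in A_0.
\end{equation}

\emph{Stage 2: localisation.} Let $\epsilon>0$ be small, with $\tau/\epsilon$ an integer. For $\sigma=0,\epsilon,\dots,\tau$, let
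\[ C_\sigma=\Cov(\xi)\quad\text{and}\quad M_\sigma=\Cov(\nu(\xi),\xi), \]
both computed conditionally on the answers for $X$ that the probe has received by time $\sigma$. We view these as operators on $v^\perp$. At each time $\sigma<\tau$, make the query $\epsilon(C_\sigma+\eta^2\Id)^{-1}$, extended by zero in the direction $v$. Let $R'$ be the sum of these queries, so that $R=t_0\Id+R'$.

\emph{Stage 3: the last query.} Draw an independent sample $\xi^*$ from the conditional law of $\xi$ at time $\tau$. Put $\ell=v+\nu(\xi^*)$ and $c=c(\xi^*)$. Let $\lambda_1,\dots,\lambda_{n-1}$ be the eigenvalues of $(t_0/\eta)(C_\tau+\eta^2\Id)$ on $v^\perp$. Let $W'$ be spanned by $\ell$ and the eigenvectors with $\lambda_i<1/2$. Finally, make the query $\eta^{-2}\ell\ell^{\mathsf T}$.

Property (2) is immediate. The total has norm at most $t_0+(\tau+64d^{10})\eta^{-2}\leq d^{11}\eta^{-2}$, as required in (1). For the remaining claims, we follow $C_\sigma$ and $M_\sigma$ through Stage 2. By Lemma \ref{small}, the expected increments of their traces in one step are, up to errors $O(\epsilon^{3/2})$,
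\begin{align*}
-\epsilon\tr\big(C_\sigma^2(C_\sigma+\eta^2\Id)^{-1}\big)&\leq-\epsilon\tr C_\sigma+\epsilon n\eta^2,\\
-\epsilon\tr\big(M_\sigma(C_\sigma+\eta^2\Id)^{-1}C_\sigma\big)&=-\epsilon\tr M_\sigma+\epsilon\eta^2\tr\big(M_\sigma(C_\sigma+\eta^2\Id)^{-1}\big).
\end{align*}
The constants in these errors may depend on $d$, $\eta$ and the support of $X$, but not on $\epsilon$. By the Cauchy--Schwarz inequality,
\[ \big|\tr\big(M_\sigma(C_\sigma+\eta^2\Id)^{-1}\big)\big|\leq8d^5\big(\tr\big(C_\sigma(C_\sigma+\eta^2\Id)^{-2}\big)\big)^{1/2}\leq d^6/\eta. \]
Initially, $\E\tr C_0\leq n/t_0$ and $\E|\tr M_0|\leq8d^5(n/t_0)^{1/2}\leq1$. Since $e^{-\tau}=\eta$, on taking $\epsilon$ sufficiently small we obtain
\begin{equation}\label{decay}
\E\tr C_\tau\leq n\eta/t_0+2n\eta^2\quad\text{and}\quad\E\tr M_\tau\leq3d^6\eta.
\end{equation}

We now prove (3). By convexity, the quantity
\[ b=F(\xi)-F(\xi^*)-\langle\nu(\xi^*),\xi-\xi^*\rangle \]
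is non-negative. As $\xi$ and $\xi^*$ are conditionally independent with the same law, $\E b=\E\tr M_\tau\leq3d^6\eta$. When $X\in A_0$, we have $c-\langle\ell,X\rangle=b$ by \eqref{graph}. In every case, $|c-\langle\ell,X\rangle|\leq8d^7(1+|X|)$. So Jensen's inequality and \eqref{near} give
\[ \E\log\big(1+|\langle\ell,X\rangle-c|/\eta\big)\ll\log d+\PP(X\notin A_0)\log(d/\eta)\ll\log d. \]

Next we bound $\dim W'$. Let $\widetilde X=X+\eta N$, with fresh noise $N$. Since $t_0\leq\eta^{-2}\leq e^{2L}$, it follows from \eqref{flat} that
\[ h(\widetilde X\mid X_{t_0})=h(\widetilde X)-h(X_{t_0})+h(X_{t_0}\mid\widetilde X)\geq\frac n2\log\frac{2\pi e}{t_0}-O(L^3). \]
By Lemma \ref{small}, the answers for $X$ in Stage 2 lower this conditional entropy by at most $(n-1)\tau/2$. On the other hand, splitting $\widetilde X$ along $v^\perp$ and $v$ shows that its conditional entropy at time $\tau$ is at most
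\[ \tfrac12\E\log\det\big(2\pi e(C_\tau+\eta^2\Id)\big)+\tfrac12\log\big(2\pi e(n/t_0+\eta^2)\big). \]
Comparing these bounds gives $\E\sum_i\log\lambda_i\geq-O(L^3)$. By \eqref{decay}, we also have $\E\sum_i\lambda_i\leq n+3nt_0\eta\leq n+1$. Thus
\[ \E\sum_i(\lambda_i-1-\log\lambda_i)\ll L^3. \]
Each summand is non-negative, and it exceeds $1/10$ when $\lambda_i<1/2$. Hence $\E\dim W'\ll L^3$.

Finally, we bound $\beta$. By the law of total covariance, the expectation of $C_\tau$ given the data at time $\sigma$ is at most $C_\sigma$. Each query in Stage 2 therefore contributes at most $\epsilon n$ to $\E\tr(R'(C_\tau+\eta^2\Id))$, and so this expectation is at most $n\tau$. The space $(W')^\perp$ lies in the span of $v$ and the eigenvectors with $\lambda_i\geq1/2$, and $R'v=0$. It follows that
\[ \E\beta\leq nt_0+\frac{2t_0}\eta\,\E\tr\big(R'(C_\tau+\eta^2\Id)\big)\leq\frac{3d^{22}}\eta\leq\frac t{d^2}. \]
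This proves (1), and with it Proposition \ref{probe} and Theorems \ref{main} and \ref{ent}.
\end{proof}

\end{document}
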